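\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}

\begin{document}

\title[Flexibility up to $1/2$ below Tompkins' dimension]{Flexibility of $C^{1,\theta}$ Isometric Immersions up to $\theta=1/2$ below Tompkins' Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Nash--Kuiper theorem holds in $C^{1,\theta}$ for every $\theta<1/2$ for maps from $n$-dimensional domains and tori into $\R^{2n-1}$, $n\geq3$. In this dimension smooth isometric immersions of flat tori do not exist. More generally, we raise the known exponent in every codimension $2\leq k<n$, and we exceed $1/3$ as soon as $k>n/2$. The proof removes the metric defect row by row in anisotropic coordinates and decouples groups of rows by postponing the errors they exchange. For the Monge--Amp\`ere system we also show that Lipschitz families of solutions obey a conservation law when $\theta>k/(k+2)$. As a consequence, the critical exponent for such families is exactly $1/3$ in dimension two and codimension one, and exactly $1/2$ in dimension three and codimension two.
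\end{abstract}

\maketitle

\section{Introduction}

Let $g$ be a Riemannian metric on an $n$-dimensional manifold. A $C^1$ map $u$ into $\R^{n+k}$ is an isometric immersion if, in local coordinates,
\begin{equation}\label{e:iso}
Du^TDu=g,
\end{equation}
and it is called short if $Du^TDu\leq g$. Nash and Kuiper \cite{Nash,Kuiper} proved that, for every $k\geq1$, short immersions are uniform limits of $C^1$ solutions of \eqref{e:iso}. Nothing of the kind holds for smooth solutions when $k<n$. For instance, by a theorem of Tompkins \cite{Tompkins}, a flat $n$-torus has no smooth isometric immersion into $\R^{2n-1}$.

One would like to know for which $\theta$ the Nash--Kuiper theorem survives in $C^{1,\theta}$. Two values have been proposed for the threshold. The first is $1/3$, by analogy with Onsager's conjecture for the Euler equations. The second is $1/2$, put forward by Gromov \cite{Gromov}. We refer to \cite{Inauen} for a discussion of both.

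\textbf{Codimension one: known results.} Positively curved closed surfaces in $\R^3$ are rigid for $\theta>2/3$, by work of Borisov (see \cite{CDS}). Flexibility was proved in \cite{CDS} for $\theta<1/(1+n+n^2)$, and in \cite{DIS} for $\theta<1/5$ when $n=2$. Cao, Hirsch and Inauen \cite{CHI} reached $1/(1+n^2-n)$, and Inauen \cite{Inauen} reached $1/(2n-1)$.

\textbf{Higher codimension.} In large codimension every $\theta<1$ is possible, as K\"all\'en showed \cite{Kallen}. By \cite{CHIL,IL2} it suffices that $k\geq n(n-1)/2+1$. For general $k$, Lewicka and Li \cite{LL} obtained the exponent $k/(k+n(n+1))$, and they ask how to interpolate between the best results in small and in large codimension. In the range $k<n$, $n\geq3$, none of these exponents is larger than $1/(n+2)$.

\textbf{Main results.} For $1\leq k\leq n-1$ set
\begin{equation}\label{d:theta}
\theta_*(n,k)=\begin{cases}
\dfrac{k}{2n-k}&\text{if } k\leq n/2,\\[2mm]
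\dfrac{n+k}{5n-k}&\text{if } n/2<k\leq n-2,\\[2mm]
\dfrac12&\text{if } k=n-1,\ n\geq3.
\end{cases}
\end{equation}

\begin{theorem}\label{t:main}
Let $1\leq k\leq n-1$, and let $X$ be the torus $\T^n$ or the closure of a smooth bounded open subset of $\R^n$. Let $g$ be a Riemannian metric on $X$ of class $C^{0,\beta}$, $0<\beta\leq1$, and let $\underline u\in C^1(X,\R^{n+k})$ be a short immersion with trivial normal bundle. Then for all $\varepsilon>0$ and
\[
\theta<\min\{\beta/2,\ \theta_*(n,k)\}
\]
there is an isometric immersion $u\in C^{1,\theta}(X,\R^{n+k})$ with $\|u-\underline u\|_0<\varepsilon$. If $\underline u$ is an embedding, then $u$ can be chosen to be an embedding.
\end{theorem}

\begin{remark}
The condition on the normal bundle is automatic if $X$ is contractible. Since $\T^n$ embeds in $\R^{n+1}$, every Lipschitz metric on $\T^n$, $n\geq3$, has an isometric embedding into $\R^{2n-1}$ of class $C^{1,\theta}$, for each $\theta<1/2$. This applies in particular to the flat metrics of Tompkins' theorem. For $\beta<1$ the bound $\beta/2$ cannot be improved in any codimension \cite{Kallen}, so Theorem~\ref{t:main} gives the optimal exponent for H\"older metrics in $\R^{2n-1}$.
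\end{remark}

Thus flexibility up to $1/2$ holds for $n$-manifolds in $\R^{2n-1}$ in every dimension except possibly $n=2$, the classical case of surfaces in $\R^3$. We do not settle that case, and for $k=1$ we only recover the exponent of \cite{Inauen}, with a shorter proof.

Our second result shows that the exponents $1/3$ and $1/2$ are true thresholds once parameters are allowed. It concerns the small-slope model of \eqref{e:iso}, the Monge--Amp\`ere system of \cite{Lewicka} in its weak form
\begin{equation}\label{e:MA}
Dv^TDv+2\sym Dw=A,\qquad v:\T^n\to\R^k,\quad w:\T^n\to\R^n.
\end{equation}
We call $v$ a solution if \eqref{e:MA} holds for some $w$. By Korn's inequality, $w$ is unique up to a constant and has the same H\"older regularity as $v$. Consider the following parametric form of flexibility.

\begin{enumerate}
\item[$(E_\theta)$] For every smooth positive definite $A$ and every $p\geq1$, each smooth family $(v_s)_{s\in\mathbb S^{p-1}}$ of smooth solutions extends to a family of solutions $(v_s)_{s\in\bar B^p}$ such that $s\mapsto v_s\in C^{1,\theta}$ is Lipschitz.
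\end{enumerate}

\begin{theorem}\label{t:families}
Let $1\leq k\leq n-1$ and $0<\theta<1$.
\begin{enumerate}[(i)]
\item $(E_\theta)$ holds if $\theta<\theta_*(n,k)$.
\item $(E_\theta)$ fails if $\theta>k/(k+2)$.
\end{enumerate}
In particular the critical exponent for $(E_\theta)$ equals $1/3$ if $(n,k)=(2,1)$, and it equals $1/2$ if $(n,k)=(3,2)$.
\end{theorem}

Part (ii) restricts families and makes no claim about individual solutions. For $k=1$ the identity behind it is a linearized version of the invariance of total mean curvature under bending \cite{AR}. We extend it to rough solutions with the commutator estimate of \cite{CET,CDS}.

The rest of this introduction describes the construction informally.

\subsection{Stages and steps}
The solution is the limit of a sequence of \emph{stages}. If each stage divides the defect $g-Du^TDu$ by $K$ and multiplies the $C^2$ norm by $K^\gamma$, then the sequence converges in $C^{1,\theta}$ for $\theta<1/(1+2\gamma)$. Following Inauen and Lewicka \cite{IL2}, we perform the stage on the system \eqref{e:MA} with an additional linear term, which represents the second fundamental form of the current immersion.

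A stage consists of \emph{steps}. Each of our steps has a size $\omega$ and a frequency \emph{vector} $\lambda=(\lambda_1,\dots,\lambda_n)$, and it uses one normal direction. It removes one full row of the defect and leaves errors of size $\omega^2\lambda_i\lambda_j$ in the other entries. The idea of clearing a row by repeated integration by parts is due to \cite{CHI}, and \cite{Inauen} applies it to successive rows. Our version holds in arbitrary anisotropic coordinates. It uses waves of comparable frequencies, so that it loses only constants.

\subsection{Novelties}
Say that the $i$-th direction has \emph{rate} $\rho_i$ if the $i$-th diagonal entry of the defect decays like $\omega^{2\rho_i}$ as the size $\omega$ of the steps tends to zero. The natural frequency in that direction is then $\omega^{\rho_i-1}$. A common rate $\rho$ yields the exponent $\rho/(1-\rho)$.

The first observation is that $m$ directions which take turns in using one normal reach the rate $1/(2m)$, and that three directions which alternate between two normals reach the rate $1/3$. (Alternation of normals goes back to \cite{Lewicka,IL1}.) This already gives the exponent $1/2$ for $n=3$, $k=2$.

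The second observation is that several such \emph{blocks} of directions can run simultaneously. Let a step have frequencies, in the directions of other blocks, that are smaller than the natural ones by a factor $\eta$. It then leaves errors of relative size $\eta^2$ there. A later step of the same kind can absorb off-diagonal errors of relative size $\eta$, provided that their relative frequency is at most $\eta$. Suppose we \emph{postpone} an error until $\omega$ has dropped by a factor $\tau$. Its relative size grows by $\tau^{2\rho}$, while its relative frequency drops by $\tau^{1-\rho}$. Both requirements can be met, with room to spare, exactly when $\rho<1/3$.

Finally, different blocks have different rates, and we average them by permuting the coordinates cyclically.

\subsection{Structure of the paper}
Section~\ref{s:prelim} contains the preliminaries and Section~\ref{s:step} the step. The stage is constructed in Section~\ref{s:stage}. Theorems~\ref{t:main} and~\ref{t:families} are proved in Sections~\ref{s:main} and~\ref{s:families}. The appendix lists the estimates on H\"older norms that we use.

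\subsection{Notation}
We write $\T^n=(\R/2\pi\Z)^n$, and $e_1,\dots,e_n$ for the standard basis. $\Sym_n$ is the space of symmetric matrices, with the operator norm, and $\sym M=(M+M^T)/2$. Inequalities between vectors are understood componentwise.

In Sections~\ref{s:prelim}--\ref{s:stage}, $q$ is a large integer and all functions are smooth on an open set $U\subset\R^n$. For $M>0$ and $\lambda\in(0,\infty)^n$ we write $f\in S(M,\lambda)$ if
\[
|\partial^\alpha f|\leq C_\alpha M\lambda^\alpha\qquad\text{for all multi-indices }\alpha,
\]
with constants that do not depend on $q$ or $U$. A scalar $\lambda$ stands for $(\lambda,\dots,\lambda)$. Clearly $S(M,\lambda)\cdot S(M',\lambda)\subset S(MM',\lambda)$ and $\partial_iS(M,\lambda)\subset S(M\lambda_i,\lambda)$. A fixed smooth function of an element of $S(1,\lambda)$ is again in $S(1,\lambda)$.

\section{Preliminaries: Decomposition and integration by parts}\label{s:prelim}

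For $v:U\to\R^k$, $w:U\to\R^n$ and $B=(B^1,\dots,B^k):U\to\Sym_n^k$ put
\[
\M_B(v,w)=Dv^TDv+2\sym Dw-2\,v\cdot B,\qquad v\cdot B=\sum_cv^cB^c.
\]
We call $B$ the \emph{background}. Direct computation gives two rules. The first one is
\begin{equation}\label{e:add}
\M_B\big(v+\tilde v,\ w+\tilde w-Dv^T\tilde v\big)=\M_B(v,w)+\M_{B+D^2v}(\tilde v,\tilde w).
\end{equation}
``Adding $(\tilde v,\tilde w)$ to $(v,w)$'' will always refer to the pair on the left. For the second rule let $y_i=\lambda_ix_i$ and
\[
v(x)=\omega\hat v(y),\qquad w_i(x)=\omega^2\lambda_i\hat w_i(y),\qquad B_{ij}(x)=\omega\lambda_i\lambda_j\hat B_{ij}(y).
\]
Then
\begin{equation}\label{e:scale}
\M_B(v,w)_{ij}(x)=\omega^2\lambda_i\lambda_j\,\M_{\hat B}(\hat v,\hat w)_{ij}(y).
\end{equation}

\begin{remark}\label{r:conv}
The constructions in Sections~\ref{s:prelim}--\ref{s:stage} consist of a number of operations that does not depend on $q$. Each operation is a sum, a product, a derivative, a composition with a fixed smooth map, or a multiplication by a plane wave whose frequency vector is an integer vector independent of the data. This has three consequences.
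\begin{enumerate}[(a)]
\item Each estimate involves only finitely many derivatives of the data, and for fixed $q$ the $C^2$ norms of all outputs are bounded in terms of these.
\item Periods which are multiples of $2\pi$ are preserved.
\item If the data depend on a parameter $s$ in a metric space, all estimates remain true with $\sup|f|$ replaced by $\sup|f|+\operatorname{Lip}_sf$.
\end{enumerate}
\end{remark}

\subsection{Decomposition}
We first recall the classical stage of Nash and Kuiper.

\begin{lemma}\label{l:crude}
For every compact set $\K$ of positive definite matrices there is $M\in\N$ with the following property. Let $G,B\in S(1,1)$, where $G$ takes values in $\K$, and let $Q$ be a fixed positive integer power of $q$. Then there are $v,w$ with
\[
\M_B(v,w)-G\in S(Q^{-1},Q^M),\qquad D^2v\in S(Q^M,Q^M).
\]
\end{lemma}

\begin{proof}
The matrices $\eta\otimes\eta$, $\eta\in\Z^n$, generate a convex cone that is dense in the cone of positive semidefinite matrices. Hence near any positive definite matrix, all matrices are combinations of finitely many of them with smooth positive coefficients. Using a partition of unity of the form $\sum\chi^2=1$ on $\K$, we obtain
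\[
G=\sum_{p=1}^Ma_p^2\,\eta_p\otimes\eta_p,\qquad a_p\in S(1,1),\quad\eta_p\in\Z^n.
\]
For $p=1,\dots,M$ in turn, add the pair $(\varphi_pe_1,\psi_p)$ given by
\[
\varphi_p=\sqrt2\,Q^{-p}a_p\sin(Q^p\eta_p\cdot x),\qquad
\psi_p=-\tfrac14Q^{-p}a_p^2\sin(2Q^p\eta_p\cdot x)\,\eta_p.
\]
We have $\nabla\varphi_p\otimes\nabla\varphi_p+2\sym D\psi_p-a_p^2\eta_p\otimes\eta_p\in S(Q^{-p},Q^p)$. The background at that moment lies in $S(Q^{p-1},Q^{p-1})$, so its product with $\varphi_p$ lies in $S(Q^{-1},Q^p)$. The claim follows from \eqref{e:add}.
\end{proof}

\subsection{Integration by parts}
Let $\mathcal S=S\big(1,(q^{-1},1,\dots,1)\big)$, the class of functions that vary slowly in $y_1$. Let $\mathcal P$ be the class of real functions of the form
\[
f=\sum_{0<|m|\leq2n}f_m\,e^{imy_1},\qquad f_m\in\mathcal S.
\]

\begin{lemma}\label{l:ibp}
Let $J\in\N$ and $f_1,\dots,f_n\in\mathcal P$. Then there is $\psi\in\mathcal P^n$ such that $f_j+2(\sym D\psi)_{1j}\in S(q^{-J},1)$ for $j=1,\dots,n$.
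\end{lemma}

\begin{proof}
For $f\in\mathcal P$ define
\[
If=\sum_m\sum_{p=0}^{J-1}(-1)^p(im)^{-p-1}(\partial_1^pf_m)\,e^{imy_1}\in\mathcal P.
\]
The sum for $\partial_1If$ telescopes, and $\partial_1If-f\in S(q^{-J},1)$. The derivatives $\partial_j$, $j\geq2$, preserve $\mathcal P$. We may therefore take $\psi_1=-\frac12If_1$ and $\psi_j=-I(f_j+\partial_j\psi_1)$ for $j\geq2$.
\end{proof}

\section{Step perturbation}\label{s:step}

A step is specified by a \emph{direction} $a\in\{1,\dots,n\}$, a size $\omega>0$ and a frequency vector $\lambda\in\N^n$. We denote by $\lambda^-$ the vector $\lambda$ with its $a$-th entry divided by $q$.

\begin{proposition}[Step perturbation]\label{p:step}
Let $J\in\N$. Let $E,B:U\to\Sym_n$, where $E$ vanishes outside the $a$-th row and column, and assume that for all $j$
\begin{equation}\label{a:step}
E_{aj}\in S(q^{-1}\omega^2\lambda_a\lambda_j,\lambda^-),\qquad B_{aj}\in S(\omega\lambda_a\lambda_j,\lambda^-).
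\end{equation}
If $q$ is large, there are $\varphi\in S(\omega,\lambda)$ and $\psi:U\to\R^n$ such that
\begin{equation}\label{e:step}
\nabla\varphi\otimes\nabla\varphi+2\sym D\psi-2\varphi B=\omega^2\lambda_a^2\,e_a\otimes e_a+E+R,
\end{equation}
where
\begin{alignat}{2}
R_{aj}&\in S(q^{-J}\omega^2\lambda_a\lambda_j,\lambda)&\qquad&\text{for all }j,\label{e:row}\\
R_{ij}+2\varphi B_{ij}&\in S(\omega^2\lambda_i\lambda_j,\lambda)&&\text{for }i,j\neq a.\label{e:rest}
\end{alignat}
\end{proposition}

\begin{proof}
By \eqref{e:scale} we may assume $a=1$, $\omega=1$ and $\lambda=(1,\dots,1)$. Let $b\in q^{-1}\mathcal S$ be the first row of $E$, and set
\[
\xi_1=e_1-\sum_{j\geq2}e_j,\qquad \xi_j=je_1+e_j\quad(2\leq j\leq n).
\]
These vectors form a basis, and their sum is a positive multiple of $e_1$. Hence there are smooth positive functions $\alpha_j$, defined near $0\in\R^n$, with $\frac12\sum_j\alpha_j(z)^2j\,\xi_j=e_1+z$.

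We fix the amplitudes by an iteration in the spirit of K\"all\'en \cite{Kallen}. Let $z^0=b$ and
\[
z^{p+1}=b-\frac12\sum_j\partial_1\big(\alpha_j(z^p)\big)\,\nabla\big(\alpha_j(z^p)\big).
\]
The derivative $\partial_1$ maps $\mathcal S$ into $q^{-1}\mathcal S$. It follows by induction that $z^p\in q^{-1}\mathcal S$, so that the iteration is well defined for large $q$, and that $z^{p+1}-z^p\in q^{-p-1}\mathcal S$. Put
\[
a_j=\alpha_j(z^J)\in\mathcal S,\qquad\varphi=\sum_ja_j\sin(\xi_j\cdot y)\in\mathcal P.
\]
The first components $1,\dots,n$ of the $\xi_j$ are distinct and positive. Therefore
\[
\nabla\varphi\otimes\nabla\varphi=\frac12\sum_j\big(a_j^2\,\xi_j\otimes\xi_j+\nabla a_j\otimes\nabla a_j\big)+P,
\]
where the entries of $P$ lie in $\mathcal P$. The first row of the sum equals $e_1+b+z^J-z^{J+1}$. The entries of the first row of $P-2\varphi B$ lie in $\mathcal P$, by \eqref{a:step}. Applying Lemma~\ref{l:ibp} to them we get $\psi$ and \eqref{e:row}. Finally, \eqref{e:rest} holds because $\varphi,\psi\in S(1,1)$.
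\end{proof}

\section{Iterative Proposition: Stage}\label{s:stage}

\begin{proposition}[Stage]\label{p:stage}
Let $0<\theta<\theta_*(n,k)$ and $\gamma=(1-\theta)/(2\theta)$, and let $\K$ be a compact set of positive definite matrices. There is $N\in\N$ such that for every $C_0$ there are arbitrarily large numbers $K$, and constants $C_K$, with the following property. If $G:U\to\K$ and $B:U\to\Sym_n^k$ are smooth and $\|G\|_N+\|B\|_N\leq C_0$, then there are smooth $v,w$ with
\[
\|\M_B(v,w)-G\|_0\leq K^{-1},\qquad[v]_2\leq K^\gamma,\qquad\|v\|_2+\|w\|_2\leq C_K.
\]
\end{proposition}

We obtain the stage as a composition of $n$ substages, each of which reduces the defect at different rates in different directions.

\subsection{Blocks}
Fix a multiple $L$ of $12\,n!$. We split the indices $1,\dots,n$ into consecutive blocks $I_1,\dots,I_P$. Each block has its own components of $v$, and each index $i$ has an integer exponent $r_i$. There are four kinds of blocks.
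\[
\begin{array}{lccl}
\text{kind}&\text{indices}&\text{components of }v&r_i\\\hline
\text{single}&1&1&L/3-1\\
\text{pair}&2&1&L/4-1\\
m\text{-cycle}&m\geq2&1&L/(2m)-1\\
\text{triple}&3&2&L/3-1
\end{array}
\]
In the three cases of \eqref{d:theta} we take, in this order:
\begin{itemize}
\item $k-1$ pairs, followed by one $(n-2k+2)$-cycle;
\item $2k-n$ singles, followed by $n-k$ pairs;
\item $n-3$ singles, followed by one triple.
\end{itemize}
In each case this uses $n$ indices and $k$ components, and $1\leq r_i\leq L/3-1$. A cycle or a triple occurs only as the last block, and $r_j\leq L/4-1$ for every $j$ in a pair or after a pair. With $\bar r=\sum_ir_i$, the quotient $(\bar r+n)/L$ equals $k/2$, $(n+k)/6$ and $n/3$ respectively. Hence
\begin{equation}\label{e:limit}
\lim_{L\to\infty}\frac{\bar r}{nL-\bar r}=\theta_*(n,k).
\end{equation}

\subsection{Substages}

\begin{proposition}[Substage]\label{p:substage}
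Let $\K$ be a compact set of positive definite matrices. There is $c_0=c_0(n,L,\K)\in\N$ such that the following holds for every $T\in\N$ and all large $q$. Put $\Lambda_i=q^{c_0+(L-r_i)T}$. If $G,B\in S(1,1)$ and $G$ takes values in $\K$, then there are $v,w$ with
\begin{align}
\big(\M_B(v,w)-G\big)_{ij}&\in S\big(q^{c_0-(r_i+r_j)T},\Lambda\big),\label{e:sub1}\\
\partial_i\partial_jv&\in S\big(q^{c_0+(L-r_i-r_j)T},\Lambda\big).\label{e:sub2}
\end{align}
\end{proposition}

\begin{proof}
\textbf{Step 1: The schedule.} Let $F$ be a power of $q$, to be fixed in Step~2, and define
\[
\omega_t=q^{-L-1-Lt}F^{-1},\qquad F_i(t)=q^{(L-r_i)t}F,\qquad d_b=nL^{P+1-b}.
\]
The natural size of the entry $(i,j)$ at time $t$ is
\[
N_{ij}(t)=\omega_t^2F_i(t)F_j(t)=q^{-2L-2-(r_i+r_j)t}.
\]
For every time $t=0,1,2,\dots$ and every block $I_b$ we define a step $(b,t)$ of size $\omega_t$. Its direction $a_t$ runs through $I_b$ cyclically as $t$ increases. It acts on the component of $v$ that belongs to the block; a triple uses its two components alternately. We suppress $b$ in the notation for its frequency vector $\lambda_t$. For $i\in I_c$, $c\neq b$, we set
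\begin{equation}\label{d:foreign}
\lambda_{t,i}=\begin{cases}q^{-2Ld_b}F_i(t)&\text{if }c>b,\\ q^{-4Ld_c}F_i(t)&\text{if }c<b.\end{cases}
\end{equation}
For $i\in I_b$ the definition depends on the kind of block.
\begin{itemize}
\item \emph{Single:} $\lambda_{t,i}=F_i(t)$.
\item \emph{Pair:} $\lambda_{t,i}=F_i(t)$ if $i=a_t$, and $\lambda_{t,i}=F_i(t-1)$ otherwise.
\item \emph{Cycle or triple:} $\lambda_{0,i}=F$, and
\[
\lambda_{t+1,i}=\begin{cases}q^{L+1}\lambda_{t,i}&\text{if }i\neq a_t,\\ q^{L+1-h}\lambda_{t,i}&\text{if }i=a_t,\end{cases}
\]
where $h=L/2$ for a cycle and $h=L$ for a triple.
\end{itemize}
In the last case $r_i=h/|I_b|-1$, and the number of times $t'<t$ with $a_{t'}=i$ differs from $t/|I_b|$ by less than one. So in all cases
\begin{equation}\label{e:own}
q^{-L}F_i(t)\leq\lambda_{t,i}\leq q^LF_i(t)\qquad(i\in I_b).
\end{equation}
Inspection of the definitions also shows that, within each block,
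\begin{equation}\label{e:mono}
\lambda_t\leq\lambda_{t+1}^-\leq\lambda_{t+1}.
\end{equation}
Moreover, $\omega_t^{1/2}\lambda_{t,i}$ does not decrease from $t$ to $t+1$ in a single or a cycle, and from $t$ to $t+2$ in a pair or a triple. If $\lambda_{t,i}$ is a fixed multiple of $F_i(t)$ along these times, this holds because $r_i\leq L/2$. For the indices of a cycle the factor is at least $q^{-L/2+L+1-h}=q$. For the indices of a triple it is at least $q^{-L+2L+2-h}=q^2$, because $a_t\neq a_{t+1}$.

We say that a function is \emph{admissible in position $(i,j)$} for the step $(b,t)$ if $a_t\in\{i,j\}$ and the function belongs to $S(q^{-1}\omega_t^2\lambda_{t,i}\lambda_{t,j},\lambda_t^-)$.

\medskip
\textbf{Step 2: Initial reduction.} We will carry out the steps with $t\leq T$, in the order of increasing $t$. Their constant contributions add up to
\[
G_0=\sum_b\sum_{t\leq T}\omega_t^2\lambda_{t,a_t}^2\,e_{a_t}\otimes e_{a_t}=O(q^{-2}).
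\]
We begin by applying Lemma~\ref{l:crude} to $G-G_0$, which takes values in a fixed compact neighborhood of $\K$. The numbers $\omega_t^2\lambda_{t,i}\lambda_{t,j}$ do not depend on $F$. We choose $Q$ so that $Q^{-1}\leq q^{-1}\omega_t^2\lambda_{t,i}\lambda_{t,j}$ for all steps with $t<n$ and all $i,j$. Then we choose $F$ so that, for all steps and all $i,j$,
\begin{equation}\label{e:F}
Q^M\leq\lambda_{t,i}^-,\qquad Q^M\leq\omega_t\lambda_{t,i}\lambda_{t,j}.
\end{equation}
This is possible since $F_i(t)$ and $\omega_tF_i(t)F_j(t)$ are proportional to $F$ and increase with $t$. Both $Q$ and $F$ are powers of $q$ with exponents independent of $T$.

Let $R^0$ be the error in Lemma~\ref{l:crude}. For $i\leq j$, the entry $R^0_{ij}$ is admissible for the first step with direction $i$, and we \emph{assign} it to that step.

\medskip
\textbf{Step 3: Performing a step.} Suppose that we have reached the step $(b,t)$, and that finitely many admissible errors have been assigned to it. Let $E$ be the symmetric matrix formed by the negatives of their sums, in their respective positions. Let $v^c$ be the component on which the step acts, and let $\tilde B=B^c+D^2v^c$ be its current background.

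Each earlier step $(b,t')$ acting on $v^c$ has contributed a term in $S(\omega_{t'}\lambda_{t',i}\lambda_{t',j},\lambda_{t'})$ to $\tilde B_{ij}$. The remaining part of $\tilde B$ lies in $S(Q^M,Q^M)$. By \eqref{e:F} and the monotonicity properties of Step~1,
\begin{equation}\label{e:B}
\tilde B_{ij}\in\begin{cases}
S\big(\omega_t\lambda_{t,i}\lambda_{t,j}+\omega_{t-1}\lambda_{t-1,i}\lambda_{t-1,j},\ \lambda_t^-\big)&\text{for a pair},\\
S\big(\omega_t\lambda_{t,i}\lambda_{t,j},\ \lambda_t^-\big)&\text{otherwise}.
\end{cases}
\end{equation}
For a pair and $i=a_t$ we have
\[
\omega_{t-1}\lambda_{t-1,i}=q^{L-2(L-r_i)}\omega_t\lambda_{t,i}\leq\omega_t\lambda_{t,i}.
\]
So \eqref{a:step} holds in all cases. We apply Proposition~\ref{p:step} with $J=LT$ and add $(\varphi e_c,\psi)$ to $(v,w)$. By \eqref{e:add} and \eqref{e:step}, this contributes the corresponding term of $G_0$, cancels the assigned errors, and creates a new error $R$.

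The entries of $R$ in row and column $a_t$ lie in $S(q^{-LT},\lambda_t)$ and are left as they are. By \eqref{e:rest} and \eqref{e:B}, the other entries satisfy
\begin{equation}\label{e:R}
R_{ij}\in S(q^L\omega_t^2\lambda_{t,i}\lambda_{t,j},\lambda_t),
\end{equation}
and the factor $q^L$ is needed only for pairs.

\medskip
\textbf{Step 4: Assigning the new errors.} Let $i\leq j$, with $i,j\neq a_t$, and let $I_c$ be the block that contains $i$. Thus $j$ lies in $I_c$ or in a later block. We claim that $R_{ij}$ is admissible for some step $(c,t')$ with $t'>t$, and we assign it to that step. We write $\lambda'$ for the frequency vector of $(c,t')$. If its direction is $i$, then \eqref{d:foreign} and \eqref{e:own} give
\begin{equation}\label{e:cap}
\omega_{t'}^2\lambda_i'\lambda_j'\geq q^{-L-2Ld_c}N_{ij}(t').
\end{equation}
We also note that $r_l\leq L/3-1$ implies
\begin{equation}\label{e:delay}
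\frac{N_{ij}(t)}{N_{ij}(t')}\leq q^{(2L/3-2)(t'-t)},\qquad
\frac{F_l(t')}{F_l(t)}\geq q^{(2L/3+1)(t'-t)}.
\end{equation}

\emph{Case 1: $c<b$.} Let $t'$ be the first time $t'\geq t+3d_c$ at which the block $I_c$ has direction $i$. Then $t'\leq t+3d_c+n$. By \eqref{e:R}, the size of $R_{ij}$ is at most $q^{2L-4Ld_c}N_{ij}(t)$. By \eqref{e:cap} and \eqref{e:delay}, its ratio to $\omega_{t'}^2\lambda_i'\lambda_j'$ is at most
\[
q^{2L-4Ld_c}\cdot q^{2Ld_c-6d_c+nL}\cdot q^{L+2Ld_c}=q^{(n+3)L-6d_c}\leq q^{-1}.
\]
It remains to compare the frequencies. If $l$ lies in $I_c$ or in a later block, then
\[
\lambda_l'\geq q^{-2Ld_c}F_l(t')\geq q^{3d_c}F_l(t)\geq q\,\lambda_{t,l}.
\]
If $l$ lies in an earlier block, then \eqref{d:foreign} prescribes the same factor for both steps, and so $\lambda_l'\geq q\lambda_{t,l}$ again.

\emph{Case 2: $c>b$.} Let $t'$ be the first time $t'\geq t+6d_b$ at which $I_c$ has direction $i$. Now the size of $R_{ij}$ is at most $q^{L-4Ld_b}N_{ij}(t)$, and its ratio to $\omega_{t'}^2\lambda_i'\lambda_j'$ is at most
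\[
q^{L-4Ld_b}\cdot q^{4Ld_b-12d_b+nL}\cdot q^{L+2Ld_c}=q^{(n+2)L+2Ld_c-12d_b}\leq q^{-1},
\]
since $d_b\geq Ld_c$ and $d_b\geq nL$. If $l$ lies in $I_b$ or in a later block, then
\[
\lambda_l'\geq q^{-4Ld_b}F_l(t')\geq q^{6d_b}F_l(t)\geq q\,\lambda_{t,l}.
\]
Indices in earlier blocks are treated as in Case~1.

\emph{Case 3: $c=b$.} The condition on the frequencies holds for every $t'>t$ by \eqref{e:mono}. The block is not a single, since $i\neq a_t$.

If it is a cycle or a triple, then it is the last block, so $j\in I_b$. Let $t'>t$ be the first time with $a_{t'}\in\{i,j\}$. At each of the times $t,\dots,t'-1$ the direction differs from $i$ and $j$, so that both $\omega\lambda_i$ and $\omega\lambda_j$ are multiplied by $q$. Hence $\omega_t^2\lambda_{t,i}\lambda_{t,j}\leq q^{-2}\omega_{t'}^2\lambda_i'\lambda_j'$, as required.

If it is a pair, take $t'=t+1$. Then $a_{t'}=i$, and either $j=i$ or $j$ lies in a later block. By \eqref{e:rest} and \eqref{e:B}, the size of $R_{ij}$ is at most
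\[
\omega_t^2\lambda_{t,i}\lambda_{t,j}+\omega_t\omega_{t-1}\lambda_{t-1,i}\lambda_{t-1,j}.
\]
We have $\lambda_i'=q^{2(L-r_i)}\lambda_{t,i}=q^{2(L-r_i)}\lambda_{t-1,i}$, as well as $\lambda_j'\geq q^{L-r_j}\lambda_{t,j}$ and $\lambda_j'=q^{2(L-r_j)}\lambda_{t-1,j}$. The ratios of the two terms to $\omega_{t+1}^2\lambda_i'\lambda_j'$ are therefore at most $q^{2r_i+r_j-L}$ and $q^{2r_i+2r_j-L}$. Both are smaller than $q^{-1}$, because $r_i,r_j\leq L/4-1$. This proves the claim.

\medskip
\textbf{Step 5: Conclusion.} After the steps with $t\leq T$, the entry $(\M_B(v,w)-G)_{ij}$ is a sum of terms of two types. The first are the remainders of size $q^{-LT}$ from Step~3. The second are the errors assigned to steps with $t'>T$. Being admissible, these have size at most $q^{2L}N_{ij}(t')\leq q^{-(r_i+r_j)T}$. All frequencies that have been used are at most $q^LF_l(T)$ in the direction $l$. The second derivatives $\partial_i\partial_j$ of all perturbations have size at most $q^{2L}\omega_TF_i(T)F_j(T)$. This gives \eqref{e:sub1} and \eqref{e:sub2} with $q^{c_0}=q^LF$.
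\end{proof}

\subsection{Proof of Proposition \ref{p:stage}}
By \eqref{e:limit} we can fix $L$ with $(nL-2\bar r)/(2\bar r)<\gamma$. Let $c_0$ be the constant of Proposition~\ref{p:substage} for a compact neighborhood of $\K\cup\{\Id\}$. Fix $T>c_0$ so large that
\begin{equation}\label{e:T}
2nc_0+1+(nL-2\bar r)T\leq\gamma\,(2\bar rT-2nc_0-1).
\end{equation}
Put $\omega=q^{-LT}$, and let $G_1$ be the diagonal matrix with entries $\omega^2\Lambda_i^2=q^{2c_0-2r_iT}$. It tends to zero as $q\to\infty$.

Apply Proposition~\ref{p:substage} to $G-G_1$ and $B$. By \eqref{e:add}, it remains to treat the defect $G-\M_B(v,w)$ with the background $B+D^2v$. We rescale this problem by \eqref{e:scale}, with size $\omega$ and frequency vector $\Lambda$. By \eqref{e:sub1} and \eqref{e:sub2}, the rescaled defect lies in $\Id+S(q^{-c_0},1)$ and the rescaled background lies in $S(1,1)$. So we are again in the initial situation.

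We repeat the procedure, shifting the roles of the coordinates cyclically each time, until $n$ substages have been performed. In the last one we do not subtract $G_1$. Each coordinate has then received each of the exponents $r_1,\dots,r_n$ exactly once. Undoing the rescalings, and using $r_i+r_j\leq L$ for the second estimate, we find
\[
\|\M_B(v,w)-G\|_0\leq Cq^{2nc_0-2\bar rT},\qquad[v]_2\leq Cq^{2nc_0+(nL-2\bar r)T}.
\]
By \eqref{e:T}, the first two assertions hold with $K=q^{2\bar rT-2nc_0-1}$ for all large $q$. The existence of $N$ and $C_K$ follows from Remark~\ref{r:conv}(a).\qed

\section{Proof of Theorem \ref{t:main}}\label{s:main}

The passage from Proposition~\ref{p:stage} to isometric immersions follows \cite{CDS,IL2}. We give the details for completeness. Fix $\theta<\theta'<\min\{\beta/2,\theta_*\}$, and apply Proposition~\ref{p:stage} with $\theta'$ and $\K=\{G:|G-\Id|\leq3/4\}$. Set
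\[
\delta_j=\delta_0(8/K)^j,\qquad\mu_j=\mu_0\Lambda^j,\qquad\ell_j=\frac1{m\mu_j},\qquad\Lambda=\big\lceil C_1K^{1/(2\theta')}\big\rceil.
\]
The parameters are chosen in the following order: a large integer $m$, the constants $C_0$ and $C_1\geq1$, a large $K$, a small $\delta_0$, the initial map $u_0$, and finally a large integer $\mu_0$. Constants $C$ do not depend on $K$ or on any later choice. Constants $C_K$ may also depend on $K$.

\subsection{Initial short immersion}
After multiplying $\underline u$ by a number slightly smaller than one, we may assume that it is strictly short. If $X\neq\T^n$, we extend $g$ and $\underline u$ to a collar neighborhood of $X$ on which all hypotheses persist. Let $X_0$ be this neighborhood, or the torus.

We use the Nash--Kuiper theorem in the following form \cite{Nash,Kuiper,EM}. A strictly short immersion of a compact Riemannian manifold into a Euclidean space of higher dimension is a uniform limit of $C^1$ isometric immersions regularly homotopic to it, and these may be taken to be embeddings if it is an embedding. We apply this to a smooth approximation of $g-\delta_0\Id$ and smooth the result. We obtain a smooth immersion (or embedding) $u_0$ with
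\[
\|u_0-\underline u\|_0<\varepsilon/2,\qquad\|g-Du_0^TDu_0-\delta_0\Id\|_0\leq\delta_0/2.
\]
Its normal bundle is trivial, so it has a smooth orthonormal normal frame $\nu^0$.

\subsection{Iteration}
We construct smooth maps $u_j$ on sets $X_j$ such that
\begin{gather}
\|g-Du_j^TDu_j-\delta_j\Id\|_0\leq\delta_j/2,\qquad[u_j]_2\leq\delta_j^{1/2}\mu_j,\label{e:ind}\\
\mu_j\|u_{j+1}-u_j\|_0+[u_{j+1}-u_j]_1\leq C_K\delta_j^{1/2}.\label{e:incr}
\end{gather}
Here $X_{j+1}$ consists of the points of $X_j$ at distance more than $\ell_j$ from its boundary. If $\mu_0$ is large, then all $X_j$ contain $X$, and \eqref{e:ind} holds for $j=0$.

Given $u_j$, write $\delta=\delta_j$ and $\ell=\ell_j$, and let $u_\ell$, $g_\ell$ be the mollifications of $u_j$, $g$ at scale $\ell$. By \eqref{e:incr}, $Du_\ell$ is within $C_K\delta_0^{1/2}$ of $Du_0$. For small $\delta_0$ we can therefore project $\nu^0$ to the normal spaces of $u_\ell$ and orthonormalize. This gives a normal frame $\nu_1,\dots,\nu_k$ of $u_\ell$. Let also $\tau=Du_\ell(Du_\ell^TDu_\ell)^{-1}$. These fields are smooth functions of $(Du_\ell,\nu^0)$, and $\delta_j^{1/2}\mu_j$ increases with $j$. Hence, for large $\mu_0$,
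\begin{equation}\label{e:frames}
[Du_\ell]_p+[\nu_c]_p+[\tau]_p\leq C\delta^{1/2}\ell^{-p}\qquad(1\leq p\leq N+2).
\end{equation}
As functions of $y=x/\ell$, define
\[
G=\delta^{-1}\big(g_\ell-Du_\ell^TDu_\ell-\delta_{j+1}\Id\big),\qquad B^c_{il}=\ell\,\delta^{-1/2}\,\nu_c\cdot\partial_i\partial_lu_\ell,
\]
where the derivatives of $u_\ell$ are taken in $x$. By \eqref{e:ind} and the commutator estimate \eqref{e:comm},
\[
|G-\Id|\leq\frac12+\frac{C(n,k)}{m^2}+\frac8K\leq\frac34.
\]
The same estimates and \eqref{e:frames} give $\|G\|_N+\|B\|_N\leq C_0$ in the variable $y$. Let $(v,w)$ be given by Proposition~\ref{p:stage}, and set
\[
u_{j+1}(x)=u_\ell(x)+\ell\delta^{1/2}\sum_cv^c(x/\ell)\,\nu_c(x)+\ell\delta\,\tau(x)\,w(x/\ell).
\]
On the torus this map is periodic by Remark~\ref{r:conv}(b), since $1/\ell\in\N$. Estimate \eqref{e:incr} is clear.

We have $Du_\ell^T\nu_c=0$, $Du_\ell^T\tau=\Id$ and $\partial_iu_\ell\cdot\partial_l\nu_c=-\nu_c\cdot\partial_i\partial_lu_\ell$. Together with \eqref{e:frames}, this yields
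\[
Du_{j+1}^TDu_{j+1}=Du_\ell^TDu_\ell+\delta\,\M_B(v,w)(x/\ell)+O(C_K\delta^{3/2}).
\]
Consequently
\[
\|g-Du_{j+1}^TDu_{j+1}-\delta_{j+1}\Id\|_0\leq\delta/K+C_K\delta^{3/2}+C\ell^\beta.
\]
The first term equals $\delta_{j+1}/8$. The second is at most $\delta_{j+1}/8$ if $\delta_0$ is small. So is the third if $\mu_0$ is large, because $\Lambda^\beta\geq K$. Finally, as $\gamma+\frac12=\frac1{2\theta'}$,
\[
[u_{j+1}]_2\leq\delta^{1/2}\mu_j\big(CK^\gamma+C_K\delta^{1/2}\big)\leq C_1K^\gamma\delta^{1/2}\mu_j\leq\delta_{j+1}^{1/2}\mu_{j+1}
\]
for a suitable $C_1$ and small $\delta_0$. This proves \eqref{e:ind} for $j+1$.

\subsection{Convergence}
Interpolating between \eqref{e:ind} and \eqref{e:incr} gives $\|u_{j+1}-u_j\|_{1,\theta}\leq C_K\delta_j^{1/2}\mu_j^\theta$ on $X$. The right-hand sides form a geometric sequence with ratio at most $CK^{(\theta/\theta'-1)/2}$, which is smaller than one for large $K$. Hence $u_j\to u$ in $C^{1,\theta}(X)$, and $u$ is isometric by \eqref{e:ind}. Moreover,
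\[
\|u-u_0\|_0\leq C_K\delta_0^{1/2}/\mu_0,\qquad[u-u_0]_1\leq C_K\delta_0^{1/2}.
\]
The first bound is smaller than $\varepsilon/2$ for large $\mu_0$. For small $\delta_0$, the second bound shows that $u$ is injective on all subsets of $X$ of diameter less than some number that depends on $u_0$ but not on $\mu_0$. If $u_0$ is an embedding, the first bound then shows that $u$ is injective for large $\mu_0$.\qed

\section{Proof of Theorem \ref{t:families}}\label{s:families}

For matrix fields on $\T^n$ we write $M\equiv M'$ if $M-M'$ is a symmetric gradient. By Korn's inequality this relation is preserved under uniform limits.

\subsection{Flexibility of families}
Fix $\theta<\theta'<\theta_*$. Let $\K$ be a compact set of positive definite matrices which contains the $3\epsilon$-neighborhood of the range of $A$, for some $\epsilon>0$. We define $\mu_j$ and $\ell_j$ as in Section~\ref{s:main}, and now take $\delta_j=(C_2/K)^j$, where the large constant $C_2$ is chosen before $K$.

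Let $t_j=1-2^{-j-1}$. Define $\chi_j(s)$ to be $1$ for $|s|\leq t_j$, to be $0$ for $|s|\geq t_{j+1}$, and to be $\cos\big(2^{j+1}\pi(|s|-t_j)\big)$ in between. Put
\[
\kappa_j=\sum_{i\geq j}\chi_i^2(\delta_i-\delta_{i+1}),\qquad\bar v_s=\sqrt{1-\kappa_0(s)}\;v_{s/|s|},\qquad H=D^2\bar v.
\]
The function $\sqrt{1-\kappa_0}$ is Lipschitz, vanishes for $|s|\leq1/2$, and equals $1$ for $|s|=1$. Thus $\bar v$ is smooth in $x$ and Lipschitz in $s$, it extends the given family, and $D\bar v^TD\bar v\equiv(1-\kappa_0)A$. By \eqref{e:add} it suffices to find a Lipschitz family $h_s\in C^{1,\theta}$ that vanishes for $|s|=1$ and satisfies
\[
\mathcal Q(h):=Dh^TDh-2h\cdot H\equiv\kappa_0A.
\]

Write $|f|_j=\sup|f|+2^{-j}\operatorname{Lip}_sf$. By Remark~\ref{r:conv}(c), Proposition~\ref{p:stage} holds for these norms, uniformly in $j$. The estimates of the appendix hold for them as well, by linearity or bilinearity. Starting from $h_0=E_0=0$, we construct $h_j$ and $E_j$ which vanish for $|s|\geq t_j$ and satisfy
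\begin{gather*}
\mathcal Q(h_j)\equiv(\kappa_0-\kappa_j)A-E_j,\qquad|E_j|_j\leq\epsilon\delta_j,\qquad|D^2h_j|_j\leq\delta_j^{1/2}\mu_j,\\
\mu_j|h_{j+1}-h_j|_j+|D(h_{j+1}-h_j)|_j\leq C_K\delta_j^{1/2}.
\end{gather*}
In particular $|h_j|_j\leq1$ if $\mu_0$ is large.

Write $h=h_j$, $\ell=\ell_j$ and $\chi=\chi_j$. Mollifying in $x$ we find
\[
\mathcal Q(h_\ell)\equiv(\kappa_0-\kappa_j)A-F-F',
\]
where
\begin{align*}
F&=(E_j)_\ell+(Dh^TDh)_\ell-Dh_\ell^TDh_\ell,\\
F'&=(\kappa_0-\kappa_j)(A-A_\ell)-2\big((h\cdot H)_\ell-h_\ell\cdot H\big).
\end{align*}
Both fields vanish for $|s|\geq t_j$. Also $|F|_j\leq2\epsilon\delta_j$ for large $m$, and $|F'|_j\leq C\ell$.

As functions of $x/\ell$, the fields
\[
G=\delta_j^{-1}\big((\delta_j-\delta_{j+1})A+F\big),\qquad B=\ell\,\delta_j^{-1/2}(H+D^2h_\ell)
\]
satisfy the hypotheses of Proposition~\ref{p:stage}. After rescaling, the proposition gives $V$ with
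\[
DV^TDV-2V\cdot(H+D^2h_\ell)\equiv(\delta_j-\delta_{j+1})A+F+R,
\]
where $|R|_j\leq\delta_j/K$, $|D^2V|_j\leq\delta_j^{1/2}\ell^{-1}K^\gamma$ and $\ell^{-1}|V|_j+|DV|_j\leq C_K\delta_j^{1/2}$.

Set $h_{j+1}=h_\ell+\chi V$. Where $\chi\neq1$ we have $F=0$ and $h_\ell=0$. Hence \eqref{e:add} gives $\mathcal Q(h_{j+1})\equiv(\kappa_0-\kappa_{j+1})A-E_{j+1}$, with
\[
E_{j+1}=F'-\chi^2R+2\chi(1-\chi)V\cdot H.
\]
Both $h_{j+1}$ and $E_{j+1}$ vanish for $|s|\geq t_{j+1}$. Since $|\chi|_j\leq C$,
\[
|E_{j+1}|_j\leq C\delta_j/K+C_K\ell_j\leq\epsilon\delta_{j+1}
\]
if $C_2$ and $\mu_0$ are large; here we used $\Lambda\geq K$. The bounds for $h_{j+1}$ follow as in Section~\ref{s:main}.

By interpolation, the Lipschitz norm of $s\mapsto h_{j+1}-h_j\in C^{1,\theta}$ is at most $C_K2^j\delta_j^{1/2}\mu_j^\theta$. This is summable for large $K$. Since $\kappa_j\to0$, the limit $h$ has the required properties, and (i) is proved.

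\subsection{A conservation law}
In this subsection $n=k+1$. For smooth scalar functions $\varphi_1,\dots,\varphi_k$ on $\T^n$ define, with summation over repeated indices,
\[
\sigma(\varphi_1,\dots,\varphi_k)^{ij}=\epsilon^{ii_1\dots i_k}\epsilon^{jj_1\dots j_k}\,\partial_{i_1}\partial_{j_1}\varphi_1\cdots\partial_{i_k}\partial_{j_k}\varphi_k.
\]
This matrix field is symmetric and divergence free, so it is orthogonal to symmetric gradients. The form
\[
\mathcal I(f_1,f_2,\varphi_1,\dots,\varphi_k)=\int\sigma(\varphi_1,\dots,\varphi_k):\nabla f_1\otimes\nabla f_2=-\int f_1\,\sigma(\varphi_1,\dots,\varphi_k):D^2f_2
\]
is symmetric in all $k+2$ arguments. Indeed, the first expression is symmetric in $f_1,f_2$, and the second is symmetric in $f_2,\varphi_1,\dots,\varphi_k$. In particular
\[
\mathcal I(f,\dots,f)=-n!\int f\det D^2f.
\]

\begin{proposition}\label{p:law}
Let $n=k+1$ and $k/(k+2)<\theta<1$. Let $(v_s)_{s\in\bar B^k}$ be a Lipschitz family of $C^{1,\theta}$ solutions of \eqref{e:MA}, for a fixed smooth $A$. Suppose that $v_s=fs$ for $|s|=1$, where $f$ is a smooth scalar function. Then $\int f\det D^2f=0$.
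\end{proposition}

\begin{proof}
Let $z=v_\ell$ be the mollification in $x$. It is Lipschitz in $s$ with values in every Sobolev space, and hence differentiable for almost every $s$. We have
\begin{equation}\label{e:moll}
Dz^TDz\equiv A_\ell-\Gamma,\qquad\Gamma=(Dv^TDv)_\ell-Dz^TDz.
\end{equation}
By the Lipschitz assumption and the estimates of the appendix,
\begin{equation}\label{e:sizes}
|D^2z|+|\partial_sD^2z|\leq C\ell^{\theta-1},\qquad|\Gamma|+|\partial_s\Gamma|\leq C\ell^{2\theta}.
\end{equation}
For a $k\times k$ array $Z$ of functions put
\[
\sigma[Z]=\sum_\pi\operatorname{sgn}(\pi)\,\sigma(Z_{1\pi(1)},\dots,Z_{k\pi(k)}).
\]
Let $Z=(\partial_{s_j}z^c)_{c,j}$, and let $Z^j$ be obtained from $Z$ by replacing the $j$-th column with $z$. Cramer's rule gives the identity
\[
|z|^2\det Z=\sum_j(z\cdot\partial_{s_j}z)\det Z^j
\]
between polynomials of degree $k+2$ in the commuting symbols $z^c$ and $\partial_{s_j}z^c$. Since $\mathcal I$ is a symmetric multilinear form, we may apply it to both sides. This gives
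\[
\int\sigma[Z]:Dz^TDz=\frac12\sum_j\int\sigma[Z^j]:\partial_{s_j}(Dz^TDz).
\]
We insert \eqref{e:moll} and use that $A$ does not depend on $s$. By \eqref{e:sizes},
\begin{equation}\label{e:flux}
\int\sigma[Z]:A_\ell=\int\sigma[Z]:\Gamma-\frac12\sum_j\int\sigma[Z^j]:\partial_{s_j}\Gamma=O\big(\ell^{(k+2)\theta-k}\big).
\end{equation}

For fixed $x$, the entries of $\sigma[Z]$ are linear combinations of the Jacobians, with respect to $s$, of the Lipschitz maps $s\mapsto(\partial_{i_1}\partial_{j_1}z^1,\dots,\partial_{i_k}\partial_{j_k}z^k)$. Their integrals over $B^k$ depend only on the boundary values. We may therefore compute them for the family $f_\ell s$, and we find
\[
\int_{B^k}\int\sigma[Z]:A_\ell\,dx\,ds=|B^k|\int\sigma(f_\ell,\dots,f_\ell):A_\ell.
\]
Since $A\equiv\nabla f\otimes\nabla f$, the right-hand side tends to $|B^k|\,\mathcal I(f,\dots,f)$ as $\ell\to0$. The left-hand side tends to zero by \eqref{e:flux}.
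\end{proof}

\subsection{Proof of Theorem \ref{t:families}(ii)}
Let $n>k$, and let $M$ be a large integer. Set $f_0=\sum_{i=1}^nM^{-i}\cos(M^ix_i)$ and
\[
w_i=\frac{\sin(2M^ix_i)}{8M^i}+\sum_{j>i}\frac{\sin(M^ix_i)\cos(M^jx_j)}{M^j}.
\]
Then $\nabla f_0\otimes\nabla f_0+2\sym Dw=\frac12\Id+O(1/M)$. Put
\[
f=f_0+\eta\varphi,\qquad\varphi=\prod_{i=1}^{k+1}\cos(M^ix_i),\qquad A=\nabla f\otimes\nabla f+2\sym Dw.
\]
For small $\eta$ the field $A$ is positive definite. The maps $v_s=fs$, $s\in\mathbb S^{k-1}$, form a smooth family of smooth solutions of \eqref{e:MA}.

Solutions restrict to solutions on the subtorus $\T^{k+1}\times\{0\}$. On this subtorus, $\int f\det D^2f$ is a polynomial in $\eta$. By the symmetry of $\mathcal I$, its derivative at $\eta=0$ is
\[
(k+2)\int\varphi\det D^2f_0=(k+2)\prod_{i=1}^{k+1}(-M^i)\int\varphi^2\neq0.
\]
So we can choose a small $\eta$ for which $\int f\det D^2f\neq0$. By Proposition~\ref{p:law}, the family then has no Lipschitz extension to $\bar B^k$ by $C^{1,\theta}$ solutions when $\theta>k/(k+2)$.\qed

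\appendix
\section{H\"older spaces: interpolation and regularization}

We write $[f]_p$ for the supremum of the derivatives of order $p$, $\|f\|_p=\sum_{i\leq p}[f]_i$, and $[f]_{0,\theta}$ for the H\"older seminorm. Also $\|f\|_{1,\theta}=\|f\|_1+[Df]_{0,\theta}$. On the torus and on smooth bounded domains,
\[
\|f\|_{1,\theta}\leq C\|f\|_1^{1-\theta}\|f\|_2^\theta.
\]
Let $f_\ell$ be the convolution of $f$ with a nonnegative radial mollifier of unit mass supported in the ball of radius $\ell$. For $0<\theta\leq1$ and integers $p,r\geq0$, the following estimates hold at distance at least $\ell$ from the boundary (see \cite{CDS}):
\begin{gather}
[f_\ell]_{r+p}\leq C\ell^{-p}[f]_r,\qquad[f_\ell]_{1}\leq C\ell^{\theta-1}[f]_{0,\theta},\qquad\|f-f_\ell\|_0\leq C\ell^\theta[f]_{0,\theta},\\
\big[(fh)_\ell-f_\ell h_\ell\big]_p\leq C\ell^{2\theta-p}[f]_{0,\theta}[h]_{0,\theta}.\label{e:comm}
\end{gather}
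Only the oscillation of $f$ and $h$ on balls of radius $\ell$ enters, so for $\theta=1$ the seminorm may be replaced by $[\,\cdot\,]_1$.

\end{document}
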